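\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sX}{\mathcal{X}}
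\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}

\title{Endomorphisms without totally invariant subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f\colon X\to X$ be a polarised, or more generally int-amplified, endomorphism of a normal complex projective variety. We prove that if $f$ has no non-trivial totally invariant closed subset, then $X$ is a finite quotient of a product of an abelian variety and weighted projective spaces. Conversely, every such quotient has an endomorphism of this kind. As an application we classify the minimal totally invariant subvarieties of int-amplified endomorphisms of arbitrary normal projective varieties.
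\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

Let $X$ be a normal projective variety of positive dimension. By an endomorphism we mean a surjective, hence finite, morphism $f\colon X\to X$. It is polarised if $f^*H\sim qH$ for an ample divisor $H$ and some $q>1$, and int-amplified if $f^*H-H$ is ample for some ample $H$. A closed subset $Z\subset X$ is totally invariant if $f^{-1}(Z)=Z$. We say that $f$ is \emph{non-exceptional} if $\emptyset$ and $X$ are the only such subsets. Equivalently, the backward orbit of every point is Zariski dense. The basic examples are the multiplication maps of an abelian variety and the general endomorphisms of $\PP^n$ of degree at least two.

On $\PP^n$ the totally invariant subvarieties are now understood. Broustet and H\"oring \cite{BH26} studied the singularities of totally invariant hypersurfaces and deduced that in $\PP^4$ they are unions of hyperplanes. Luo and Meng \cite{LM26} then proved the linearity conjecture in every dimension and codimension, and Matsuzawa and Yoshikawa \cite{MY26} described the reducible case. For a general ambient space one meets a more basic problem. A totally invariant subvariety carries an int-amplified endomorphism itself, so one has to know which varieties have such a map.

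\begin{question}\label{question}
Let $X$ be a $\Q$-factorial klt projective variety with an int-amplified endomorphism. Is some quasi-\'etale cover of $X$ a toric fibration over an abelian variety?
\end{question}

This question is due to Meng and Zhong (see the introduction of \cite{JL26}) and extends a question of Fakhruddin \cite[Question 4.4]{Fak03}. Yoshikawa \cite{Yos21} obtained a fibration whose general fibre is of Fano type, and Kawakami and Totaro \cite{KT25} proved Bott vanishing. Jiang and Luo \cite{JL26} gave a positive answer when $X$ is smooth and the endomorphism is Galois. Other toric characterisations, for example \cite{HN11, MZ19}, start from a large totally invariant divisor.

We settle the opposite case, in which there is no invariant subvariety to work with. No assumption is made on the dimension, the Picard number, or the singularities beyond normality. Call \emph{standard product} a variety
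$$
A\times P_1\times\cdots\times P_r,
$$
where $A$ is an abelian variety, possibly a point, and $P_1,\dots,P_r$ are weighted projective spaces, $r\geq 0$.

\begin{theorem}\label{thm:main}
For a normal projective variety $X$ of positive dimension the following are equivalent.
\begin{enumerate}[\rm (a)]
\item $X$ has an int-amplified endomorphism, and no closed subset $\emptyset\neq Z\subsetneq X$ is totally invariant under all the endomorphisms of $X$.
\item $X$ is the quotient of a standard product by a finite group.
\item $X$ has a non-exceptional polarised endomorphism.
\end{enumerate}
In this case the quotient map in {\rm (b)} can be chosen quasi-\'etale, and such that every endomorphism of $X$ has an iterate induced by a product of endomorphisms of the factors.
\end{theorem}

One can read this as an analogue for endomorphisms of the Borel--Remmert theorem on homogeneous varieties. The same products, with ordinary projective spaces, appear in the description of the smooth images of abelian varieties \cite{DHP08}.

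Every endomorphism contains a non-exceptional one, possibly on a point. So we obtain a counterpart of the linearity theorem for an arbitrary ambient space.

\begin{corollary}\label{cor:minimal}
Let $f$ be an int-amplified endomorphism of a normal projective variety $X$. Let $Z$ be minimal among the non-empty closed subsets that are totally invariant under an iterate of $f$. Then $Z$ is a normal variety and a finite quotient of a standard product. Every such quotient occurs in this way.
\end{corollary}

For manifolds the weights disappear.

\begin{corollary}\label{cor:smooth}
A projective manifold of positive dimension has a non-exceptional int-amplified endomorphism if and only if it is a finite \'etale quotient of some $A\times\PP^{n_1}\times\cdots\times\PP^{n_r}$ with $A$ an abelian variety.
\end{corollary}

We do not answer Question \ref{question} for the varieties in which some non-trivial closed subset is totally invariant under all the endomorphisms.

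\subsection{Strategy of proof}

Under assumption (a) every point is the image of a smooth point, so $X$ has quotient singularities by Xu's recent solution of Gurjar's conjecture \cite{Xu26a}. A counting argument in the style of Briend and Duval \cite{BD01} gives, over every point, a backward branch of bounded multiplicity. We show that this forces the orbifold tangent bundle to be nef, even on curves inside the branch locus (Section \ref{sec:nef}). The structure theorems of Yoshikawa \cite{Yos21} and Wang \cite{Wan22}, together with two splitting arguments, then reduce the problem to a simply connected Fano orbifold $V$ of Picard number one.

On $V$ we study rational curves with one orbifold point and of minimal degree. The key step is Proposition \ref{prop:key}: a covector at a very general point which extends to a section of the cotangent bundle along one of these curves extends along all of them. To see this we pull a ruled surface back by a high iterate of $f$. The cotangent bundle of the source becomes negligible against the polarisation, and the Kawamata--Viehweg theorem provides the extension. It follows that the tangent bundle is ample on all the curves of the family, and we conclude with an orbifold version of Mori's argument \cite{Mor79}.

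Minimal rational curves were applied to finite morphisms and endomorphisms by Hwang, Mok and Nakayama \cite{HM99, HN11}. A constancy statement like Proposition \ref{prop:key} was proved by Fang and Sun \cite{FS26} for Fano manifolds with Frobenius semipositive tangent bundle, by an argument on ruled surfaces in positive characteristic. Orbifold rational curves were used in Mori theory by Chen and Tseng \cite{CT09}, and by Li and Zhou \cite{LZ25} in connection with characterisations of weighted projective spaces.

\section{Notations and basic results}

All varieties are defined over $\C$, and we follow \cite{KM98} for the minimal model program. A finite surjective morphism between normal varieties is open. Its local degrees are multiplicative under composition, and their sum over a fibre is the degree. It is quasi-\'etale if it is \'etale in codimension one.

Let $f$ be int-amplified. We can choose a very ample $H$ and $0<\theta<1$ such that $\theta f^*H-H$ is ample. Then
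\begin{equation}\label{eq:theta}
\theta^k(f^k)^*H-H \ \text{ is nef for all } k\geq 0.
\end{equation}
As $f^*$ is an automorphism of the nef cone, this implies $(f^*)^{-k}\to 0$ on $N^1(X)$.

\begin{lemma}\label{lem:dense}
Let $X$ be a normal projective variety.
\begin{enumerate}[\rm (1)]
\item If $h$ is an endomorphism and $Z$ is closed with $h^{-1}(Z)\subset Z$, then $h^{-1}(Z)=Z$.
\item If $X$ satisfies condition {\rm (a)} of Theorem \ref{thm:main}, then for every $x\in X$ the union of the sets $h^{-1}(x)$, over all endomorphisms $h$, is Zariski dense.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $k$ we have $h^{-k-1}(Z)=h^{-k}(Z)$, and applying $h^k$ gives (1). Since endomorphisms are open, the closure of the union in (2) satisfies the assumption of (1) for every $h$.
\end{proof}

\begin{lemma}\label{lem:branches}
Let $f$ be an int-amplified endomorphism of a normal projective variety $X$. There is a dense open set $U\subset X_\reg$ such that for all $x\in U$ and $k\in\N$ the map $f^k$ is \'etale at some point of $f^{-k}(x)$.
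\end{lemma}

\begin{proof}
Set $n=\dim X$, $d=\deg f$ and $H_k=(f^k)^*H$. Let $\Sigma\subsetneq X$ be a closed set containing $X_\sing$ such that $f$ is \'etale over $X\setminus\Sigma$. Let $W$ be a component of $\Sigma$, of dimension $j<n$. There are $j$ members of $|H|$ through a given point $x$ which cut $f^k(W)$ in a finite set. Moreover $W$ is a component of a complete intersection of $n-j$ divisors proportional to $H$. Using \eqref{eq:theta} we obtain
$$
\#(f^{-k}(x)\cap W)\leq H_k^j\cdot W\leq c_W\,H_k^j\cdot H^{n-j}\leq c_W\,\theta^kd^kH^n .
$$
Thus $\#(f^{-k}(x)\cap\Sigma)\leq c\,\theta^kd^k$ with $c$ independent of $x$ and $k$.

Fix $m$ with $c\sum_{k>m}\theta^k<1$, and let $U$ be the complement of $\bigcup_{k=0}^mf^k(\Sigma)$. For $x\in U$ let $N_k$ be the number of $y\in f^{-k}(x)$ such that none of $y,f(y),\dots,f^k(y)$ is in $\Sigma$. Then $N_k=d^k$ for $k\leq m$, and $N_{k+1}\geq dN_k-c\,\theta^{k+1}d^{k+1}$. Hence $N_k>0$ for every $k$.
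\end{proof}

An \emph{orbifold} is a normal variety $X$ with quotient singularities. We denote by $\sX$ the associated smooth Deligne--Mumford stack. It is isomorphic to $X$ over $X_\reg$, and its stabilisers contain no pseudo-reflections. We say that $T_\sX$ is nef if its pull-back under every morphism from a smooth projective curve to $\sX$ is nef.

By purity of the branch locus, a quasi-\'etale cover of $X$ induces an \'etale cover of $\sX$, and a finite surjective morphism from a manifold $Y$ to $X$ lifts to a finite flat morphism $Y\to\sX$. If $X$ is projective, such a manifold $Y$ exists by \cite[Thm.~2.18]{EHKV01} and \cite[Thm.~1]{KV04}. The converse is a recent theorem.

\begin{theorem}[{\cite{Xu26a}}]\label{thm:xu}
Let $(Y,y)\to(X,x)$ be a finite surjective map of complex analytic germs with $Y$ smooth and $X$ normal. Then $(X,x)$ is a quotient singularity.
\end{theorem}

\begin{definition}
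Let $X$ be a projective orbifold with an ample Cartier divisor $H$. A growing sequence of covers consists of a projective manifold $Y$, an ample divisor $L$ on $Y$, and finite surjective morphisms $g_k\colon Y\to X$ such that $g_k^*H-kL$ is ample for all $k\geq 1$.
\end{definition}

If $f$ is int-amplified, $h$ is an endomorphism and $p\colon Y\to X$ is finite surjective, then by \eqref{eq:theta} a subsequence of $(h\circ f^j\circ p)_{j}$ is growing.

\begin{proposition}\label{prop:bounded}
Assume that $X$ satisfies condition {\rm (a)} of Theorem \ref{thm:main}. Then $X$ is an orbifold with the following property.
\begin{enumerate}
\item[$(*)$] For every $x\in X$ there are $\mu\in\N$ and a growing sequence of covers $g_k$ such that each $g_k$ has local degree at most $\mu$ at some point of $g_k^{-1}(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f$ be int-amplified and let $U$ be as in Lemma \ref{lem:branches}. By Lemma \ref{lem:dense} we have $x\in h(U)$ for some endomorphism $h$. So Theorem \ref{thm:xu} applies at every point of $X$. For $(*)$ take a subsequence of $h\circ f^j\circ p$ and $\mu=\deg h\cdot\deg p$.
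\end{proof}

\section{Positivity of the tangent bundle}\label{sec:nef}

The tangent map $T_Y\to g_k^*T_\sX$ shows at once that $T_\sX$ is nef on the curves that lie in none of the branch loci. For the other curves we use the leading term of this map in the normal directions.

\begin{proposition}\label{prop:nef}
Let $X$ be a projective orbifold with property $(*)$. Then $T_\sX$ is nef.
\end{proposition}

\begin{proof}
Let $\nu\colon C\to\sX$ be a morphism from a smooth projective curve, and set $E=\nu^*\Omega_\sX$. Let $t$ be the supremum of $\deg M/\deg(C'/C)$ over all finite covers $C'\to C$ and all line subbundles $M\subset E|_{C'}$. Then $t$ is the smallest real number such that the twisted bundle $E^*\langle t\rangle$ is nef. In particular a line subsheaf of $S^jE$ has degree at most $jt$. Arguing by contradiction we assume $t>0$.

Fix $c\in C$ and take $\mu$ and $g_k$ as in $(*)$ for the image of $c$. Choose $a>0$ such that $\Omega_Y$ is a subbundle of a sum of copies of $\sO_Y(aL)$. We claim that every line subbundle $M\subset E$ satisfies
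\begin{equation}\label{eq:contract}
\deg M\leq\Bigl(1-\frac1\mu\Bigr)t+\frac ak\,\deg\nu^*H .
\end{equation}
Applied to all the covers $C'$, with the same $\mu$ and $g_k$, this gives $t/\mu\leq\frac ak\deg\nu^*H$ for every $k$, a contradiction.

\emph{Proof of the claim.} The map $(\mathrm{id},\nu)\colon C\to C\times\sX$ is unramified. Gluing small neighbourhoods of its local lifts to the orbifold charts, we get a complex manifold $N\supset C$ with an \'etale map $N\to C\times\sX$. The conormal bundle of $C$ in $N$ is $E$. The manifold $N'=N\times_{\sX,g_k}Y$ is finite and flat over $N$. Let $\wt N$ be the blowup of $N$ along $C$, let $P$ be the exceptional divisor and $\xi=-P|_P$. Let $\wt N'$ be the normalisation of $\wt N\times_NN'$, and denote by $P'$ the pull-back of $P$. Every component $P_i$ of $P'$ is finite and surjective over $P$.

The inclusion $M\subset E$ is a nowhere vanishing section $\alpha$ of $\Omega_\sX\otimes M^{-1}$ along $C$. Extend it to $N$, locally on $C$, and apply $g_k^*\Omega_\sX\to\Omega_Y$. This yields local sections $\beta$ of $\Omega_Y\otimes M^{-1}$ on $\wt N'$, and the difference of two of them vanishes on the divisor $P'$. So the rational number
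$$
s=\min\Bigl(1,\ \min_i\frac{\ord_{P_i}\beta}{\ord_{P_i}P'}\Bigr)
$$
is well defined. If $ms\in\N$, then $\beta^m$ is a local section of $S^m\Omega_Y\otimes M^{-m}\otimes\sO(-msP')$ by normality.

The fibre of $N$ over $c$ is an orbifold chart. Choose in it a line through the origin on which $\alpha(c)$ is not zero. By $(*)$ its preimage in $N'$ has a branch $w\mapsto y(w)$ which maps to the line by $w\mapsto w^e$ with $e\leq\mu$. Along the lift of this arc to $\wt N'$ the divisor $P'$ has order $e$. On the other hand $\beta$ has order at most $e-1$, since its value on $y'(w)$ has order exactly $e-1$. Therefore
$$
s\leq 1-\frac1e\leq 1-\frac1\mu .
$$

Choose $P_i$ where the minimum is attained. Since $s<1$, the restrictions of the $\beta^m$ to $P_i$ glue to a non-zero section of $S^m\Omega_Y\otimes M^{-m}\otimes\sO(-msP')|_{P_i}$. Thus $aL+s\xi-M$ is $\Q$-effective on $P_i$, and so is $\frac akH+s\xi-M$. The latter is pulled back from $P$, hence is $\Q$-effective on $P$. The direct image of $\sO_P(j\xi)$ on $C$ is $S^jE$, so $\deg M-\frac ak\deg\nu^*H\leq st$. This proves \eqref{eq:contract}.
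\end{proof}

The following fact is well known for manifolds.

\begin{lemma}\label{lem:effnef}
Let $X$ be a projective orbifold with $T_\sX$ nef. Then $-K_X$ and all the effective divisors are nef.
\end{lemma}

\begin{proof}
Let $D$ be effective and keep the notation $C\subset N$ of the last proof. The leading term along $C$ of the equation of $D$ is a non-zero section of $S^jE\otimes\nu^*\sO(D)$ for some $j\geq0$. Since $E^*$ is nef, $\deg\nu^*D\geq0$. The statement for $-K_X$ is clear.
\end{proof}

\section{Twisted rational curves}\label{sec:curves}

In this section and the next, $V$ is a projective orbifold of dimension $n\geq2$ with an ample Cartier divisor $H$. We assume that
\begin{center}
$-K_V$ is ample, \quad $T_\sV$ is nef, \quad $V_\reg$ is simply connected.
\end{center}

For $e\geq1$ let $\sC_e$ be the weighted projective stack with coordinates $(s,t)$ of weights $(1,e)$. Its coarse space is $\PP^1$, and the only point that can be stacky is $\infty=\{s=0\}\simeq B\mu_e$. We have $\sO(\infty)=\sO(1)$ and $T_{\sC_e}=\sO(e+1)$. For $b\geq -e$ one has $h^0(\sO(b))=\lfloor b/e\rfloor+1$, and $H^1(\sO(b))=0$ if and only if $b\geq-e$.

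A \emph{twisted line} is a non-constant representable morphism $\gamma\colon\sC_e\to\sV$. Vector bundles on $\sC_e$ split \cite[Thm.~2.4]{MT16}, so
\begin{equation}\label{eq:split}
\gamma^*T_\sV\simeq\sO(b_1)\oplus\cdots\oplus\sO(b_n),\qquad b_i\geq0 .
\end{equation}
For a non-stacky point $p\in\sC_e$ we set
$$
\sN(\gamma,p)=\text{image of } H^0(\sC_e,\gamma^*\Omega_\sV)\to\Omega_{\sV,\gamma(p)} .
$$
Its dimension is the number of $b_i$ equal to zero. For $p\neq\infty$ we see from \eqref{eq:split} that
\begin{equation}\label{eq:perp}
\sN(\gamma,p)^\perp=\{v(p)\mid v\in H^0(\sC_e,\gamma^*T_\sV(-\infty))\}.
\end{equation}

Twisted lines exist, since a klt Fano variety contains a free rational curve in its smooth locus \cite[Thm.~1.1]{Xu26b}. Let $\delta\in\N$ be the minimal $H$-degree of a twisted line, for all $e$.

Every twisted stable map of genus zero and degree $\delta$ with one marking is then a twisted line. Indeed a reducible one has two distinct end components. One of them is unmarked, so it is a twisted line and takes up the whole degree. The other is contracted and has at most two special points, which contradicts stability.

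Let $\sM$ be a connected component of the stack of these maps. It is a proper Deligne--Mumford stack, quasi-finite over the space of stable maps to $V$ \cite[Thm.~1.4.1]{AV02}. Restriction to $\infty$ defines a morphism $\sM\to\sZ$ to a connected component of the rigidified inertia stack of $\sV$, which is smooth and proper \cite[\S3.4, \S4.4]{AGV08}. For $\zeta\in\sZ$ we write $z(\zeta)$ for its image in $V$. By \eqref{eq:split} the bundles $\gamma^*T_\sV$ and $\gamma^*T_\sV(-\infty)$ have no $H^1$, so $\sM$ and $\sM\to\sZ$ are smooth.

Let $\sU\to\sM$ be the universal curve, $\sU^\circ$ the complement of the marking, and $\ev\colon\sU\to\sV$ the evaluation. By \eqref{eq:split} the map $\ev$ is smooth on $\sU^\circ$, and on all of $\sU$ if $e=1$. If $e>1$, the marking is mapped to $V_\sing$. So in both cases $\ev$ is smooth and proper over $V_\reg$. Since $V_\reg$ is simply connected,
\begin{equation}\label{eq:irred}
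\text{the fibre $\sU_x$ of $\ev$ is irreducible for every $x\in V_\reg$.}
\end{equation}

We need the following form of bend-and-break.

\begin{lemma}\label{lem:bb}
The morphism $\sU\to\sZ\times\sV$ has finite fibres over the points $(\zeta,x)$ with $x\neq z(\zeta)$.
\end{lemma}

\begin{proof}
Otherwise there is a non-constant map from a smooth projective curve $B$ to such a fibre, and $B\to\sM$ is also non-constant. The coarse space of $\sU\times_\sM B$ is a ruled surface $S$ with two disjoint sections $\sigma$ and $\sigma_\infty$, both contracted by $S\to V$. As $H$ has positive degree on the rulings, the two sections are numerically equivalent. Hence $S\setminus\sigma_\infty$ is a line bundle $\Lambda$ of degree zero with zero section $\sigma$.

The Taylor coefficients along $\sigma$ of the functions in $\sO_{V,x}$ are sections of the $\Lambda^{-j}$, and one of them with $j>0$ is not zero. So $\Lambda$ is torsion. After an \'etale base change it is trivial and all the coefficients are constant. Thus all the rulings define the same stable map to $V$, a contradiction.
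\end{proof}

\section{An extension lemma for one-forms}\label{sec:extension}

We now assume in addition that $V$ has a growing sequence of covers $g_k\colon Y\to V$. The first lemma says that $\sN(\gamma,p)$ can be computed on a cover.

\begin{lemma}\label{lem:trace}
Let $g\colon Y\to V$ be one of the $g_k$. There is a dense open subset of $\sM$ whose points $\gamma$ have the following property. Let $p\neq\infty$ be such that $x=\gamma(p)\in V_\reg$ and $g$ is \'etale over $x$. Let $C'$ be the normalisation of $\sC_e\times_\sV Y$, so that the points of $C'$ over $p$ are the points of $g^{-1}(x)$. Let $\eta\in\Omega_{V,x}$, and assume that there is a section $\beta\in H^0(C',\Omega_Y|_{C'})$ whose value at each of these points is $g^*\eta$. Then $\eta\in\sN(\gamma,p)$.
\end{lemma}

\begin{proof}
In the coarse universal curve, consider the union of the marking and of the preimages of $V_\sing$ and the branch locus of $g$. We take the open subset of $\sM$ over which this reduced closed set is \'etale.

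By \eqref{eq:perp} we have to show that $\eta(v(p))=0$ for $v\in H^0(\gamma^*T_\sV(-\infty))$. Since $H^1(\gamma^*T_\sV(-\infty))=0$, the section $v$ is the derivative of a family $\gamma_\tau\colon\sC_e\to\sV$ over a disc $\Delta$, with $\gamma_\tau(\infty)$ constant. Let $\mathcal Y$ be the normalisation of the pull-back of $Y$ to $\sC_e\times\Delta$, with its maps
$$
q\colon\mathcal Y\to\PP^1\times\Delta,\qquad G\colon\mathcal Y\to Y .
$$
The finite map $q$ is branched along disjoint sections, which we may take to include $\{\infty\}\times\Delta$. So $\mathcal Y$ is smooth over $\Delta$ with central fibre $C'$, and over $\infty$ the map $q$ has the local form $(w,\tau)\mapsto(w^m,\tau)$.

Where $q$ is \'etale the vector field $\partial_\tau$ lifts to $\mathcal Y$, and we set
$$
\varphi(u)=\sum_{y\in q^{-1}(u,0)}\beta(y)\bigl(dG(\partial_\tau)\bigr).
$$
Locally over $\PP^1$ we can extend $\beta\circ dG$ to a holomorphic one-form on $\mathcal Y$. Its trace under $q$ is holomorphic, and $\varphi$ is the value of this trace on $\partial_\tau$ along $\tau=0$. So $\varphi$ is holomorphic on $\PP^1$, hence constant.

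The map $G$ is constant on each curve $\{w=0\}$, because it sends this curve into a fibre of $g$. Thus $\varphi(\infty)=0$. We conclude since $\varphi(p)=\deg g\cdot\eta(v(p))$.
\end{proof}

We call $(\gamma,p)\in\sU^\circ$ \emph{very general} if $\dim\sN(\gamma,p)$ is minimal and Lemma \ref{lem:trace} applies to $(\gamma,p)$ for all the $g_k$. This excludes countably many proper closed subsets.

\begin{proposition}\label{prop:key}
Let $(\gamma_0,p_0)$ be very general and $x=\gamma_0(p_0)$. Then
$$
\sN(\gamma_1,p_1)=\sN(\gamma_0,p_0)\qquad\text{for every }(\gamma_1,p_1)\in\sU_x .
$$
\end{proposition}

\begin{proof}
By the minimality of the dimension it suffices to prove the inclusion $\subset$. So let $\alpha\in H^0(\gamma_1^*\Omega_\sV)$ and $\eta=\alpha(p_1)$.

By \eqref{eq:irred} there is a smooth projective curve $B\to\sU_x$ with points $b_0,b_1$ mapping to the two given points. Set $\sS=\sU\times_\sM B$. Its coarse space $S$ is a ruled surface with a section $\sigma$ contracted to $x$. Let $F$ be the ruling over $b_1$ and $\psi=-\sigma^2$. On $S$ we have $H\equiv\delta(\sigma+\psi F)$. Fix a rational number $0<\varepsilon<1$ with $\varepsilon\psi<1$, and an exact sequence
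\begin{equation}\label{eq:resolution}
0\to\Omega_Y\to\sO_Y(a_0L)^{\oplus N_0}\to\sO_Y(a_1L)^{\oplus N_1}
\end{equation}
whose maps have constant rank. Choose $k$ with $k\varepsilon/\delta\geq\max(a_0,a_1)$ and put $g=g_k$.

Since $\sS\to\sV$ is representable, $\sS\times_\sV Y$ is a projective surface. It is finite and flat over $\sS$, and \'etale over a neighbourhood of $\sigma$. Let $S'$ be a resolution, possibly disconnected, that is an isomorphism over this neighbourhood. Denote by $\sigma'$ and $F'$ the pull-backs of $\sigma$ and $F$. The divisor $\sigma'\simeq\sigma\times g^{-1}(x)$ is smooth. For $i=0,1$ we have
$$
\sigma'+F'-a_iL\ \equiv\ (1-\varepsilon)\sigma'+\Bigl[\Bigl(\frac\varepsilon\delta\,g^*H-a_iL\Bigr)+(1-\varepsilon\psi)F'\Bigr].
$$
The bracket is the pull-back of an ample class under the generically finite map $S'\to Y\times B$, so it is nef and big. By the Kawamata--Viehweg theorem and Serre duality, $\sO_{S'}(a_iL-\sigma'-F')$ has neither $H^0$ nor $H^1$. Hence \eqref{eq:resolution} gives
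\begin{equation}\label{eq:vanishing}
H^1\bigl(S',\Omega_Y|_{S'}(-\sigma'-F')\bigr)=0 .
\end{equation}

The form $\alpha$ pulls back to a section of $\Omega_Y$ on the scheme $F'$, and $\eta$ pulls back to a locally constant section of $\Omega_Y$ on $\sigma'$. They agree on the reduced scheme $\sigma'\cap F'$, so they define a section on $\sigma'+F'$. By \eqref{eq:vanishing} it extends to $S'$.

Every component of the fibre of $\sS\times_\sV Y$ over $b_0$ meets $\sigma'$, so the normalisation $C'$ of this fibre maps to $S'$. Restricting our section to $C'$ and applying Lemma \ref{lem:trace}, we get $\eta\in\sN(\gamma_0,p_0)$.
\end{proof}

\section{Orbifolds of Fano type}

\begin{theorem}\label{thm:rho-one}
Let $V$ be a Fano orbifold of Picard number one such that $T_\sV$ is nef and $V_\reg$ is simply connected. If $V$ has a growing sequence of covers, it is a weighted projective space.
\end{theorem}

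\begin{proof}
We can assume $n=\dim V\geq2$ and use the notation of Section \ref{sec:curves}. Let $r$ be the minimal dimension of $\sN(\gamma,p)$. We have $r<n$, since $d\gamma\neq0$.

\emph{Step 1. We have $r=0$.} Assume that $r>0$. By Proposition \ref{prop:key} there is a saturated subsheaf $\sF\subset T_V$ of rank $n-r$ with $\sF_{\gamma(p)}=\sN(\gamma,p)^\perp$ for general $(\gamma,p)$. Let $\zeta\in\sZ$ be general, and let $W\subset V$ be the image of a component of the fibre $\sU_\zeta$. By \eqref{eq:perp} the tangent space of $W$ at a general point is the fibre of $\sF$. These subvarieties cover $V$, so $\sF$ is a foliation with algebraic leaves. In particular it has a non-constant rational first integral $h$. The divisor of zeros $D$ of $h$ is ample.

The function $h\circ\ev$ is constant on the components of the general fibre of $\sU\to\sZ$, so its divisor does not meet $\sU_\zeta$. Where $\ev$ is smooth, $\ev^{-1}(D)$ is contained in this divisor. Hence $W\cap D\subset\{z(\zeta)\}$, and $W\cap D=\emptyset$ if $e=1$. As $D$ is ample, we must have $e>1$ and $\dim W=1$.

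Yet a generator of $\mu_e$ acts non-trivially on the fibre of $\gamma^*T_\sV$ at $\infty$, and is not a pseudo-reflection. So at least two of the $b_i$ are not divisible by $e$. Thus $\dim W=n-r\geq2$, a contradiction.

\emph{Step 2. For every $\gamma\in\sM$ all the $b_i$ are positive.} The map $\Phi\colon\sU^\circ\to\sZ\times\sV$ is smooth at $(\gamma,p)$ if and only if $\sN(\gamma,p)=0$, by \eqref{eq:perp}. So it is generically smooth by Step 1, and it is quasi-finite over $\{x\neq z(\zeta)\}$ by Lemma \ref{lem:bb}. Thus
\begin{equation}\label{eq:dim}
\dim\sU=\dim\sZ+n .
\end{equation}
Suppose that some $\gamma$ has a trivial summand. Then the ramification divisor of $\Phi$ has a component $R$ that meets the quasi-finite locus, so $R$ dominates a divisor in $\sZ\times\sV$. By Step 1 and Proposition \ref{prop:key}, $R$ does not dominate $V$. So this divisor is $\sZ\times D$ for a prime divisor $D\subset\sV$. Since $\Phi$ ramifies along $R$, the divisor $\ev^*D$ is not reduced. This contradicts the smoothness of $\ev$ on $\sU^\circ$.

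\emph{Step 3. The twisted lines through a fixed point.} Fix a point $\zeta\colon B\mu_e\to\sV$ of $\sZ$, and set $z=z(\zeta)$. Let $\sH$ be the space of morphisms $\gamma\colon\sC_e\to\sV$ in $\sM$, together with an isomorphism $\gamma|_\infty\simeq\zeta$. It is a smooth algebraic space with tangent spaces $H^0(\gamma^*T_\sV(-\infty))$. The group $\Ga\rtimes\Gm$ of maps $(s,t)\mapsto(\lambda s,t+\kappa s^e)$ acts on $\sH$, and the quotient is the proper stack $\sM_\zeta$. By \eqref{eq:dim},
$$
\sum_i\lceil b_i/e\rceil=\dim\sH=n+1 .
$$
So by Step 2 every $\gamma\in\sH$ satisfies, up to renumbering,
\begin{equation}\label{eq:type}
e<b_1\leq2e,\qquad 0<b_2,\dots,b_n\leq e .
\end{equation}

Choose coordinates $x_i$ in a chart at $z$ on which $\mu_e$ acts with weights $a_i\in\{1,\dots,e\}$. In the chart $w\mapsto(w,1)$ of $\sC_e$, a point $\gamma\in\sH$ is given by
$$
x_i=c_iw^{a_i}+O(w^{a_i+e}).
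$$
This defines a morphism $c\colon\sH\to\C^n$ which is $\Ga$-invariant and $\Gm$-equivariant for the weights $a_i$.

If $c(\gamma)=0$, then $d\gamma$ vanishes to order at least $e$ at $\infty$. It defines a non-zero map $\sO(2e+1)\to\gamma^*T_\sV$, contrary to \eqref{eq:type}. The kernel of $dc$ is $H^0(\gamma^*T_\sV(-(e+1)\infty))$, which has dimension one by \eqref{eq:type}. The action of $\Ga$ is proper and has finite stabilisers, so it is free. We obtain an \'etale map
$$
\sH/\Ga\to\C^n\setminus\{0\}.
$$
It is proper because $\sM_\zeta$ is proper, and therefore an isomorphism on each component.

Thus a component $\sH_0$ of $\sH$ is a $\Gm$-equivariant $\Ga$-torsor over $\C^n\setminus\{0\}$. Its class lies in the part of degree $e$ of $H^1(\C^n\setminus\{0\},\sO)$, which is zero since $e>0$. So $\sH_0\simeq(\C^n\setminus\{0\})\times\C$, with weights $(a_1,\dots,a_n,e)$.

\emph{Conclusion.} Set $P=\PP(a_1,\dots,a_n,e)$ and $o=(0:\cdots:0:1)$. The stack $[\sH_0/\Gm]$ is a component of $\sU^\circ_\zeta$, and its coarse space is $P\setminus\{o\}$. By Step 2 it is \'etale over $\sV$. The induced map $P\setminus\{o\}\to V$ extends continuously by $o\mapsto z$, because $\sU_\zeta$ is proper and its marking is mapped to $z$. So we get a non-constant, hence finite, morphism $P\to V$ that is \'etale over $V_\reg\setminus\{z\}$. This open set is simply connected, so $P\simeq V$.
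\end{proof}

For Fano varieties on which every effective divisor is nef, compare the next statement with \cite{Dru16}.

\begin{proposition}\label{prop:product}
Let $F$ be a projective orbifold of Fano type with nef orbifold tangent bundle and $F_\reg$ simply connected. If $F$ has an int-amplified endomorphism $f$, it is a product of weighted projective spaces.
\end{proposition}

\begin{proof}
If $\rho(F)=1$ this is Theorem \ref{thm:rho-one}. We assume $\rho(F)\geq2$ and argue by induction on the dimension. The cone of curves of $F$ is polyhedral and nef divisors are semiample. Up to replacing $f$ by an iterate, it fixes every extremal ray, so it descends along every contraction.

Let $\pi\colon F\to B$ be the contraction of a ray. By Lemma \ref{lem:effnef} it is of fibre type, say of relative dimension $k\geq1$. As $F$ is $\Q$-factorial, a prime divisor that does not dominate $B$ is the full preimage $E_Q$ of a prime divisor $Q\subset B$. Write $\pi^*Q=m_QE_Q$ and $\Delta=\sum(1-\frac1{m_Q})Q$. The foliation $\sF\subset T_F$ defined by $\pi$ has determinant
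$$
D=-K_F+\pi^*(K_B+\Delta),
$$
which is $\pi$-ample. The map $df\colon\sF\to f^*\sF$ is defined in codimension one and generically bijective. So $f^*D-D$ is effective, hence nef. Since $(f^*)^{-j}\to0$, the class
$$
D=\sum_{j\geq1}(f^*)^{-j}(f^*D-D)
$$
is nef. Let $\varphi\colon F\to F'$ be the fibration defined by $D$. The map $(\varphi,\pi)$ is finite.

We claim that $\dim F'=k$. Otherwise two general fibres of $\pi$ have distinct images in $F'$. Then $D$ is nef and big on the klt variety $F_C=\pi^{-1}(C)$, where $C\subset B$ is a general complete intersection curve of large degree. So $D|_{F_C}\sim_\Q\Theta+\pi^*A$ with $(F_C,\Theta)$ klt and $A$ an ample $\Q$-divisor on $C$. Adjunction gives
$$
K_{F_C}+\Theta\sim_\Q\pi^*(K_C+\Delta|_C-A).
$$
By the canonical bundle formula \cite[Thm.~0.1]{Amb04}, the divisor $\Delta|_C-A$ is $\Q$-linearly equivalent to the discriminant plus a divisor of non-negative degree. Because of the multiple fibres the discriminant is at least $\Delta|_C$. This contradiction proves the claim.

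A general fibre $G$ of $\varphi$ is therefore finite and surjective over $B$, and $K_G\equiv\pi^*(K_B+\Delta)|_G$. It meets $F_\sing$ in codimension at least two, so the ramification indices of $G\to B$ over $Q$ are multiples of $m_Q$. By the Hurwitz formula they are all equal to $m_Q$, for every prime divisor $Q$. By Abhyankar's lemma the normalisation of the main component of $F\times_BG$ is then quasi-\'etale over $F$. Since $F_\reg$ is simply connected, $G\to B$ has degree one. Thus $(\varphi,\pi)$ is finite and birational, and $F\simeq F'\times B$.

Both factors are orbifolds of Fano type with nef tangent bundle and simply connected smooth locus. The map $f$ descends to int-amplified endomorphisms of them, so we conclude by induction.
\end{proof}

\section{Proof of the main results}

We use three structure theorems.
\begin{itemize}
\item A $\Q$-factorial klt projective variety with an int-amplified endomorphism has a quasi-\'etale cover whose Albanese map has general fibre of Fano type \cite[Thm.~1.3]{Yos21}.
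\item The Albanese map of a klt projective variety with nef anticanonical divisor is a locally constant fibration. That is, the variety is the quotient of $\C^g\times F$ by a diagonal action of the lattice, where $F$ is the fibre \cite[Thm.~A]{Wan22}.
\item The smooth locus of a variety of Fano type has finite fundamental group \cite[Thm.~2]{Bra21}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication (c)$\Rightarrow$(a) is trivial, and (b)$\Rightarrow$(c) is Proposition \ref{prop:converse} below. Assume (a). By Propositions \ref{prop:bounded} and \ref{prop:nef}, $X$ is an orbifold and $T_\sX$ is nef.

\emph{Step 1. A flat bundle.} By the three theorems above, a subgroup of finite index of $\Pi=\pi_1(X_\reg)$ is an extension of a lattice in $\C^g$ by a finite group. The corresponding cover of $X$ is the quotient of $\C^g\times F$ by a diagonal action of this subgroup, where $F$ is of Fano type and $F_\reg$ is simply connected.

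The group $\Pi$ is finitely generated and residually finite. For large $m$, the intersection $\Gamma$ of all its subgroups of index at most $m$ is thus a normal subgroup of finite index which acts on $\C^g$ faithfully, as a lattice. It defines a quasi-\'etale Galois cover
$$
\wt X=(\C^g\times F)/\Gamma\to X
$$
with a fibration $\pi\colon\wt X\to A=\C^g/\Gamma$. We are free to increase $m$.

Every group endomorphism of $\Pi$ preserves $\Gamma$, so every endomorphism of $X$ lifts to $\wt X$. The lift maps fibres of $\pi$ to fibres, since $F$ has no non-constant map to $A$. The lift of an int-amplified endomorphism is int-amplified and has a periodic point \cite[Thm.~5.1]{Fak03}. So $F$ has an int-amplified endomorphism. Moreover $F$ is an orbifold whose tangent bundle is a direct summand of the restriction of that of $\wt X$, hence nef. By Proposition \ref{prop:product} it is a product of weighted projective spaces.

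\emph{Step 2. The bundle is trivial.} We can assume $g>0$. Call a subvariety of $X$ or $\wt X$ \emph{horizontal} if it has dimension $g$ and the canonical divisor of the ambient variety is numerically trivial on it. By Borel's fixed point theorem the abelian group $\Gamma$ has a finite orbit in $F$. This gives a horizontal subvariety of $\wt X$, hence one of $X$.

Let $h$ be an endomorphism of $X$, with ramification divisor $R$. Then $h^*(-K_X)=-K_X+R$, and both summands are nef by Lemma \ref{lem:effnef}. So the components of the preimage of a horizontal subvariety are horizontal. By Lemma \ref{lem:dense} the horizontal subvarieties are Zariski dense in $X$, and therefore in $\wt X$.

Choose $l$ such that $-lK_F$ is Cartier and very ample, so that $\wt X\subset\PP(E)$ with $E=\pi_*\sO(-lK_{\wt X})$. The bundle $E$ comes from a representation of $\Gamma$. Hence
$$
E=\bigoplus_iL_i\otimes U_i ,
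$$
where the $L_i\in\mathrm{Pic}^0(A)$ are distinct and each $U_i$ is an iterated extension of copies of $\sO_A$. After increasing $m$, no $L_i\otimes L_j^{-1}$ with $i\neq j$ is torsion. A non-zero map $U_i\to\sO_A$ is surjective, so $U_i$ has the trivial quotient $\overline U_i=\Hom(U_i,\sO_A)^*\otimes\sO_A$.

Let $W$ be the normalisation of a horizontal subvariety of $\wt X$. The map $q\colon W\to A$ is finite and surjective, and $W\to\PP(E)$ is given by a numerically trivial quotient line bundle $q^*E\to M$. If the summand $q^*(L_i\otimes U_i)$ maps non-trivially to $M$, then $M\simeq q^*L_i$. The kernel of $q^*$ on $\mathrm{Pic}(A)$ is torsion, so this happens for exactly one $i$. Write $q_*\sO_W=\sO_A\oplus\mathcal T$. Since $H^0(\mathcal T)=0$, we have $\Hom(U_i,\mathcal T)=0$, that is
$$
\Hom(q^*U_i,\sO_W)=\Hom(U_i,\sO_A).
$$
So our subvariety is a constant section of the trivial bundle $\PP(L_i\otimes\overline U_i)$. For some $i$ such constant sections are dense in $\wt X$. Thus $\wt X\simeq A\times F$, which proves (b) with a quasi-\'etale quotient map.

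\emph{Step 3. The endomorphisms.} The horizontal subvarieties of $A\times F$ are the $A\times\{p\}$. As in Step 2, their preimages under an endomorphism of $A\times F$ are unions of horizontal subvarieties. So the endomorphism preserves both projections. An iterate fixes the extremal rays of $F$, and is then a product of endomorphisms of the factors.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:minimal}]
We can assume $f^{-1}(Z)=Z$. The map $f$ permutes the components of $Z$ and is open, so each component is totally invariant under an iterate. By minimality $Z$ is irreducible.

For the normality we use the trace, as in \cite{MY26}. Let $y\in Z$ and $x=f(y)$. The normalised trace of the finite extension of analytic local rings $\sO_{X,x}\subset\sO_{X,y}$ is a weighted mean over the fibres. Since $f^{-1}(Z)=Z$, it maps the ideal of $Z$ to the ideal of $Z$. So $\sO_{Z,x}$ is a direct summand of $\sO_{Z,y}$, and it is normal if $\sO_{Z,y}$ is normal. The non-normal locus of $Z$ thus contains its preimage. By Lemma \ref{lem:dense} and minimality it is empty.

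If $Z$ is not a point, $f|_Z$ is int-amplified and non-exceptional, so Theorem \ref{thm:main} applies. The last assertion follows from (b)$\Rightarrow$(c), with $Z=X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
A quasi-\'etale cover of a manifold is \'etale, and a smooth weighted projective space is a projective space. So this is a special case of Theorem \ref{thm:main}.
\end{proof}

\section{Existence of non-exceptional endomorphisms}

It remains to prove the implication (b)$\Rightarrow$(c). We construct equivariant endomorphisms of large degree whose local degrees stay bounded.

\begin{lemma}\label{lem:equivariant}
Let $P$ be a weighted projective space and $G\subset\Aut(P)$ a finite group. There are $N,C\in\N$ with the following property. For every large $q\equiv1 \pmod N$ there is an endomorphism of $P$ that commutes with $G$, acts as $q$ on $\mathrm{Pic}(P)$, and has local degree at most $C$ at every point.
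\end{lemma}

\begin{proof}
Write $P=(W\setminus\{0\})/\Gm$ with well-formed weights. By \cite[Thm.~4.2]{Cox95} the group $G$ has a central extension $\wt G$ by $\Gm$ that acts on $\C[W]$ by graded automorphisms. It is reductive, so we can assume that it acts linearly on $W$. The stabilisers of the non-zero vectors have bounded order. Let $\chi$ be a positive power of the determinant that is trivial on all of them, and write $\chi(t)=t^N$ for $t\in\Gm$. The kernel of $\chi$ is finite, so there are only finitely many stabilisers.

For $q=1+lN$ let $\mathcal E_q$ be the space of polynomial maps $h\colon W\to W$ such that
$$
h(\gamma w)=\chi(\gamma)^l\cdot\gamma h(w)\qquad\text{for all }\gamma\in\wt G,
$$
where $\chi(\gamma)^l\in\Gm$ acts through the weights. If $W_a\subset W$ is the subspace of weight $a$, these maps are the sections of $\bigoplus_aW_a\otimes\chi^{la}$ on $[(W\setminus\{0\})/\wt G]$. The character $\chi$ defines an ample line bundle on $P/G$. So Serre vanishing gives the following, for fixed $j$ and large $l$. If $w\neq0$ has stabiliser $K$ and $S$ is a $K$-stable slice to its orbit, then every $K$-equivariant $j$-jet of a map $(S,w)\to W$ is induced by an element of $\mathcal E_q$.

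In particular $h(w)=0$ imposes $\dim W^K$ conditions, while the orbits with stabiliser $K$ depend on at most $\dim W^K-1$ parameters. So a general $h$ vanishes only at the origin, and defines an endomorphism of $P$ commuting with $G$. The same argument, with all weights equal to one, shows that a representation of a finite group has finite homogeneous equivariant self-maps of arbitrarily large degree.

A slice at $h(w)\in W^K\setminus\{0\}$ is isomorphic to $S$ as a representation of $K$. So $h$ induces a $K$-equivariant germ $(S,0)\to(S,0)$, whose $j$-jet is arbitrary. Let $B_j$ be the closed set of equivariant $j$-jets of germs that are not finite of degree at most $j$. We bound its codimension by Tougeron's argument. Every jet becomes finite if we add a finite homogeneous equivariant map of large degree. So for $j'\gg j$ the set $B_{j'}$ is nowhere dense in the preimage of $B_j$, and the codimension of $B_j$ tends to infinity.

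Fix $j$ such that this codimension exceeds $\dim P$ for all the stabilisers. For large $l$, all the germs induced by a general $h\in\mathcal E_q$ then have degree at most $j$. We can take for $C$ the product of $j$ and the largest weight.
\end{proof}

\begin{proposition}\label{prop:converse}
Let $X=(A\times P_1\times\cdots\times P_r)/G$ be a finite quotient of a standard product of dimension $n\geq1$. Then $X$ has a non-exceptional polarised endomorphism.
\end{proposition}

\begin{proof}
An element of $G$ acts by an affine map on $A$, and by isomorphisms between the $P_i$ on the other factors. Since $H^1(G,A)$ is killed by $|G|$, we can choose the origin of $A$ such that all the translation parts are $|G|$-torsion. Then the multiplication $[l]$ commutes with $G$ if $l\equiv1\pmod{|G|}$.

Choose a factor $P_i$ in each $G$-orbit of factors, and apply Lemma \ref{lem:equivariant} to the action of its stabiliser, with $q=l^2$ for a suitable large $l$. Transporting these maps by $G$, we obtain an endomorphism
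$$
h=[l]\times h_1\times\cdots\times h_r
$$
that commutes with $G$. Its local degrees are bounded by a constant $C$ independent of $l$, and we can assume $q>C$. Let $f$ be the induced endomorphism of $X$.

Let $L$ be an ample divisor on the product that is symmetric on $A$. Since the translation parts are torsion, $L'=\sum_{\gamma\in G}\gamma^*L$ satisfies $h^*L'\sim_\Q qL'$. It descends to $X$, so $f$ is polarised with factor $q$. The local degrees of $f^k$ are at most $|G|\,C^k$.

Assume that $f$ is exceptional. Then some subvariety $Z\subsetneq X$ is totally invariant under $f^k$ for all sufficiently divisible $k$. A general point of $Z$ has $q^{k\dim Z}$ preimages, and their local degrees add up to $q^{kn}$. Thus $q^k\leq|G|\,C^k$, which is false for large $k$.
\end{proof}

\end{document}
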